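# Lower bounds for the approximability of addition chains and shift-and-add multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** A shortest addition chain for an integer $n$ has length $\lfloor\log n\rfloor+s(n)$, where $s(n)$ is the number of *small steps*. The first summand is unavoidable, so all the optimization concerns the second. For an $N$-bit input we prove the following lower bounds, both for $s(n)$ and for the number of additions needed to multiply by $n$ using additions and free shifts:

- Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, neither quantity can be approximated in polynomial time within any constant factor.
- Unless NP has randomized algorithms running in time $2^{t^\varepsilon}$ on inputs of size $t$, for every $\varepsilon>0$, neither can be approximated within a factor $o(\log N/\log\log N)$.

The main tool is a randomized encoding of a matrix as one integer, from whose addition chains one can recover monotone networks for most of the matrix. We start from a gap instance that tolerates the loss of the remaining part. This keeps the encoding polynomial in size, following an idea of Bliznets, Cygan, Komosa, Mach and Pilipczuk.

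## 1 Introduction

An *addition chain* for $n$ is a sequence $1=a_0<a_1<\dots<a_r=n$ in which every term after the first is the sum of two earlier terms, possibly equal. The least possible $r$ is denoted by $\ell(n)$. It is the number of multiplications needed to raise an element to the $n$-th power, which explains its role in computer algebra and cryptography. Knuth [12, §4.6.3] surveys the long history of the subject.

A step at most doubles the largest term, so $\ell(n)\ge\lfloor\log n\rfloor$, where logarithms are binary. The difference
$$s(n)=\ell(n)-\lfloor\log n\rfloor$$
is called the number of *small steps*. Brauer [3] proved that $s(n)\le(1+o(1))N/\log N$ for every $N$-bit integer, and Erdős [6] showed that this is tight for almost all of them. Thus approximating $\ell(n)$ within a factor $1+o(1)$ is easy, but says nothing about how well a method exploits the structure of a particular exponent. The informative measure is $s(n)$.

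A similar quantity appears in hardware design, where multiplying by a power of two is free. Let $\operatorname{add}(n)$ be the least number of additions needed to multiply by $n$ using additions and shifts.

Downey, Leong and Sethi [5] proved that finding a shortest chain containing *several* prescribed integers is NP-hard. Their proof uses the fact that each target needs its own step, and this has no counterpart for a single target. We know of no published hardness of approximation for $s(n)$ or $\operatorname{add}(n)$. The question of this paper is whether an efficient algorithm can always come within a constant factor of the optimum.

**Our results.** The answer is negative under a standard assumption.

**Theorem 1.1.** *Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, there is no constant $\gamma$ such that $s(n)$ or $\operatorname{add}(n)$ can be approximated within factor $\gamma$ in randomized polynomial time.*

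Slower reductions give growing factors. Below, $N$ is the bit length of $n$, and $t$ is the input size of a problem in NP.

**Theorem 1.2.** *Suppose that $s(n)$ or $\operatorname{add}(n)$ can be approximated within factor $\gamma(N)$ in randomized polynomial time.*

1. *If $\gamma(N)\le(\log N)^{1-\varepsilon}$ for some $\varepsilon>0$, then $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\log^{O(1)}t})$.*
2. *If $\gamma(N)=o(\log N/\log\log N)$, then $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{t^\varepsilon})$ for every $\varepsilon>0$.*

For the total length of a chain we obtain an additive lower bound.

**Corollary 1.3.** *There is $\varepsilon>0$ such that, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized polynomial-time algorithm computes $\ell(n)$ up to additive error $N^\varepsilon$.*

**Our techniques.** We encode a nonnegative $m\times m$ matrix $A$ as an integer of the form $2^\Lambda+\sum_{i,j}A_{ij}Y_iX_j$, where each $X_j$ and $Y_i$ is a sum of powers of two with random exponents. An addition-only program for the linear map $A$ gives a short chain for this integer. The converse is harder because of carries: a chain can build long runs of ones and use them to imitate subtraction.

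We show that a chain with $K$ non-doubling steps is determined by its value and $O(K\log K)$ bits of side information. Moreover, the leading bits of the value determine the corresponding part of the chain. Wherever the side information does not help to predict a random exponent, the chain must treat that exponent as a formal variable.

The side information is noise, and it may spoil some rows and columns of $A$. For our argument to protect all of them, the exponents would have to come from an exponentially large range, and the integer would be exponentially long.

Here we use the main idea of Bliznets et al. [1]. In the classic reduction from Max Cut to Optimum Linear Arrangement, a padding clique of quartic size serves to dominate an error term. They observed that if the source instance has a PCP gap, then the gap absorbs the error and linear padding suffices. In our setting the padding is the range of the exponents. We prepare matrices that remain hard after a quarter of the rows and columns are deleted, and then a polynomial range suffices.

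In the following statement, $\operatorname{sum}(A)$ is the number of additions needed to evaluate $A$. The quantity $\operatorname{net}(A)$ is the size of a smallest network representing the support of $A$ after such deletions. Both are defined in Section 2.2.

**Theorem 1.4.** *There are a constant $B_0$ and a randomized algorithm with the following properties. Given integers $C\ge1$ and $B\ge\max(m,B_0)$ and an $m\times m$ matrix $A$ with entries in $\{0,\dots,2^B\}$, it outputs an integer $n$ in time $(CB)^{O(C)}$, and:*

1. *if $\operatorname{sum}(A)\le B$, then $s(n)\le5B$ and $\operatorname{add}(n)\le5B$;*
2. *if $\operatorname{net}(A)>30CB$, then $\operatorname{add}(n)>CB$ with probability at least $2/3$.*

**Related work.** The closest hardness result is that of [5], which also represents variables by powers of two. Fiege et al. [8] recently proved NP-completeness of several shift-and-add problems, including multiplication by a constant matrix. Boyar, Matthews and Peralta [2] excluded an approximation scheme for shortest linear programs. Charikar et al. [4] related the approximability of chains with many targets to grammar compression.

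The view of a chain as a directed graph is classical [12, 15], and counting such graphs goes back to Erdős [6]. Random strings combined with incompressibility have been used to prove hardness of other minimization problems, notably by Hirahara [10].

Section 3 assembles known ingredients:

- encoding colour classes by rectangles through a diagonal, as in Orlin [14];
- Nechiporuk's lower bound for matrices without large rectangles [13];
- group-invariant matrices of this kind that become easy when subtraction is allowed [9];
- postponing all subtractions to the end of a computation [16].

See [11] for a survey of the complexity of linear operators.

**Outline of the paper.** Section 2 contains the definitions and tools. Section 3 prepares the hard matrices. The main technical part is Section 4, which proves Theorem 1.4. Section 5 derives the lower bounds, and Section 6 lists what remains open.

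## 2 Preliminaries

We write $[k]=\{1,\dots,k\}$. An algorithm approximates a function $F$ within factor $\gamma$ if, with probability at least $2/3$, its output lies in $[F(n),\gamma F(n)]$. Taking a median of independent runs raises this probability to $0.99$.

### 2.1 Adder graphs

An *adder graph* is an acyclic directed multigraph with integer edge weights $\omega$. It has one source and one sink, and the sink has a single incoming edge, called the *last edge*. Every other vertex has two incoming edges and is called an *adder*. Every vertex lies on a *full path*, that is, a path from the source to the sink.

The *value* of the graph is $\sum_\pi2^{\omega(\pi)}$, summed over all full paths. Thus an edge performs a shift and an adder performs an addition. We define $\operatorname{add}(n)$ as the least number of adders in a graph of value $n$. Our upper bounds use only nonnegative weights, so the results hold whether or not right shifts are allowed.

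A graph with $f$ adders has $2f+1$ edges and at most $2^f$ full paths. A computation of $n$ from $1$ by doublings and $f$ other additions gives a graph with at most $f$ adders. To obtain it, record the doublings as weights and discard the vertices that do not reach the sink.

**Lemma 2.1** (cf. [12]). *For every $n$ we have $\operatorname{add}(n)\le5s(n)$.*

*Proof.* Take a shortest chain, and let $f$ be the number of indices $i$ with $a_i\ne2a_{i-1}$. Each such index satisfies $i\ge2$ and $a_i\le a_{i-1}+a_{i-2}\le3a_{i-2}$. At least $f/2$ of them have the same parity, so they give disjoint pairs of consecutive steps. Hence $n\le2^{\ell(n)}(3/4)^{f/2}$, and $f\le2s(n)/\log(4/3)\le5s(n)$. ∎

### 2.2 Programs and networks

Let $A$ be an $m\times m$ matrix of nonnegative integers. An *addition program* starts with a vector $\xi$ of $m$ variables. In each step it adds two available linear forms, possibly equal. We denote by $\operatorname{sum}(A)$ the least number of steps needed to obtain all nonzero entries of $A\xi$. Every entry of $A$ is at most $2^{\operatorname{sum}(A)}$.

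A *network* for a matrix is a directed graph with a distinct source for each row and a distinct sink for each column. It must contain a path from row $i$ to column $j$ exactly when the entry $(i,j)$ is nonzero. We denote by $\operatorname{net}(A)$ the least number of arcs in a network for a submatrix obtained from $A$ by deleting at most $m/4$ rows and at most $m/4$ columns.

### 2.3 Gap problems and PCPs

Our gap comes from the following consequence of PCP constructions. As usual, $\chi$ is the chromatic number and $\alpha$ is the independence number.

**Theorem 2.2** (Feige and Kilian [7], Zuckerman [17]). *Given a graph $G$ on $k$ vertices, it is NP-hard to distinguish between $\chi(G)\le k^{1/4}$ and $\alpha(G)\le k^{1/4}$.*

The randomized reduction of [7] is enough for our purposes.

## 3 Preparing a hard matrix

The goal of this section is a gap between $\operatorname{sum}$ and $\operatorname{net}$.

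**Theorem 3.1.** *There is a polynomial-time algorithm that, given a graph $G$ on $k$ vertices, outputs an integer $B\ge m\ge k$ and an $m\times m$ matrix $A$ with entries in $\{0,\dots,2^B\}$, such that $B=k^{O(1)}$ and:*

1. *if $\chi(G)\le k^{1/4}$, then $\operatorname{sum}(A)\le B$;*
2. *if $\alpha(G)\le k^{1/4}$, then $\operatorname{net}(A)=\Omega(k^{1/2}B)$.*

We first describe the building block. Let $q$ be the least power of two with $q\ge k^2$. Put $V=\mathbb F_q^2$ and $S=\{(t,t^3):t\in\mathbb F_q\}$. Let $D$ be the $V\times V$ matrix with $D_{\sigma\tau}=1$ if $\sigma+\tau\in S$, and $D_{\sigma\tau}=0$ otherwise. Each row and each column of $D$ has $q$ ones.

**Lemma 3.2.** *Two distinct rows of $D$ have at most two common ones. Moreover, one can construct nonnegative integer matrices $E^+,E^-$ in time polynomial in $q$, such that $q^2D=E^+-E^-$ and $\operatorname{sum}(E^\pm)=O(q^2\log q)$.*

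*Proof.* The common ones of rows $\sigma\ne\sigma'$ correspond to the solutions $(t,t')$ of $(t+t',t^3+t'^3)=\sigma+\sigma'$. Write $\sigma+\sigma'=(a,a')$. If $a=0$, then $a'\neq0$ and there is no solution. Otherwise $t'=t+a$ and $at^2+a^2t+a^3=a'$, which has at most two roots.

Identify $V$ with a vector space over $\mathbb F_2$, and let $H_{\sigma\tau}=(-1)^{\langle\sigma,\tau\rangle}$. Let $\Delta$ be the diagonal matrix with $\Delta_{\rho\rho}=\sum_{\sigma\in S}(-1)^{\langle\rho,\sigma\rangle}$. Orthogonality of characters gives $H\Delta H=q^2D$.

The entries of $\Delta$ are integers of absolute value at most $q$. Using the fast Walsh–Hadamard transform, we can therefore evaluate $q^2D\xi$ with $O(q^2\log q)$ additions, subtractions and negations. Keep every intermediate result as a formal difference of two nonnegative linear forms. Each operation then costs at most two additions, and the two halves of the output define $E^+$ and $E^-$. ∎

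*Proof of Theorem 3.1.* Let $m=kq^2$. The matrix $A$ consists of $V\times V$ blocks indexed by pairs of vertices of $G$:
$$A^{uv}=\begin{cases}q^2D&\text{if }u=v,\\ E^+&\text{if }u\ne v\text{ and }uv\notin E(G),\\ 0&\text{if }uv\in E(G).\end{cases}$$
Let $B=\lceil ck^{1/4}q^3\rceil$ for a sufficiently large constant $c$. Then $B\ge m$, and the entries of $A$ are at most $2^B$.

Suppose first that $G$ has a colouring with at most $k^{1/4}$ colours. Let $I(u)$ be the colour class of $u$, and let $\xi^u$ be the vector of variables in block $u$. Since $q^2D+E^-=E^+$, block $u$ of $A\xi$ equals
$$q^2D\sum_{v\in I(u)}\xi^v\;+\sum_{v\in I(u)\setminus\{u\}}E^-\xi^v\;+\sum_{v\notin I(u),\ uv\notin E(G)}E^+\xi^v .$$
The first summand is computed once for each class, with $O(q^3)$ additions. All the vectors $E^\pm\xi^v$ cost $O(kq^2\log q)$ additions, and forming the sums costs $O(k^2q^2)$. The total is $O(k^{1/4}q^3)$, so it is at most $B$.

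Now suppose that $\alpha(G)\le k^{1/4}$. Consider a network for $A$ with at most $m/4$ rows and $m/4$ columns deleted. The diagonal blocks have $mq$ nonzero entries, with $q$ in each row and column, so at least $mq/2$ of them survive.

For each surviving entry of $A^{uu}$, fix a path from its row to its column. Charge the entry to the first arc of this path whose head either is a column or is reachable from two rows of block $u$.

The tail of this arc is reachable from only one row of block $u$. By Lemma 3.2, its head reaches at most two columns of block $u$. So an arc is charged at most twice by each block.

If blocks $u\ne v$ charge the same arc, then a row of block $u$ reaches a column of block $v$, and hence $uv\notin E(G)$. Thus at most $\alpha(G)$ blocks charge any one arc. The network therefore has at least
$$\frac{mq}{4\alpha(G)}\ge\frac{k^{3/4}q^3}{4}=\Omega(k^{1/2}B)$$
arcs. ∎

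## 4 Reduction to a single integer

This section proves Theorem 1.4. We first give the construction and the upper bound. We then establish three lemmas about small adder graphs, and finally use them to extract a network.

### 4.1 The construction

The parameters are set in the following order.

- Let $K=CB$, $T=10K$, $b=\lceil B/m\rceil$ and $P=mb$. Thus $B\le P\le2B$.
- Let $Q$ be the least power of two with $Q\ge K^{c_1C}$. The absolute constant $c_1$ is fixed in Lemma 4.3.
- Let $W$ be the least power of two with $W\ge(2P+3)Q$. Put $R=QW$ and $\Lambda=(2P+2)R$.

We take $B_0$ large enough in terms of $c_1$ that $Q\ge2T^2$ and $\log\Lambda\le K^2$. This is possible because $C\le K$.

For $\mu\in[P]$ write $\bar\mu=\lceil\mu/b\rceil\in[m]$. Choose independently and uniformly
$$x_\mu\in2\mu Q+[Q]\quad(\mu\in[P]),\qquad y_\kappa\in2\kappa R+[R]\quad(\kappa\in[P]).$$
Let $z=(x_1,\dots,x_P,y_1,\dots,y_P)$, and let $\mathcal Z$ be the set of all such vectors. Define
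$$X_j=\sum_{\mu:\ \bar\mu=j}2^{-x_\mu},\qquad w_i=\sum_jA_{ij}X_j,\qquad n(z)=2^\Lambda\Big(1+\sum_{\kappa=1}^Pw_{\bar\kappa}2^{-y_\kappa}\Big).$$
We call $\kappa$ a *window* of row $\bar\kappa$. Each row has $b$ windows, and each column has $b$ coordinates $x_\mu$.

Consecutive $x_\mu$ differ by more than $Q$, and consecutive $y_\kappa$ by more than $R$. Moreover,
$$x_\mu\le W-2Q,\qquad y_\kappa\le\Lambda-R,\qquad 0\le w_i\le2^{B-2Q}\le1/8 .$$
In particular $n(z)$ is an integer with $\lfloor\log n(z)\rfloor=\Lambda$, and it can be written down in time $K^{O(C)}$.

**Lemma 4.1.** *If $\operatorname{sum}(A)\le B$, then $s(n(z))\le5B$ and $\operatorname{add}(n(z))\le5B$ for every $z$.*

*Proof.* Compute $2,4,\dots,2^W$ by doubling. At most $P$ additions give all the numbers $2^WX_j$, and $B$ further additions give all the nonzero numbers $2^Ww_i$.

Now start from $2^W$ and put $y_0=0$. For $\kappa=1,\dots,P$, double $y_\kappa-y_{\kappa-1}$ times and add $2^Ww_{\bar\kappa}$, unless it is zero. Finally, double $\Lambda-W-y_P$ times. The result is $n(z)$.

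We have used $\Lambda$ doublings and at most $2P+B\le5B$ other additions. Sorting the terms and removing repetitions gives an addition chain. ∎

For the rest of the section, assume that $\operatorname{add}(n(z))\le K$ for at least a third of all $z\in\mathcal Z$. We will prove that $\operatorname{net}(A)\le30K$. For each such $z$, fix an adder graph $\Gamma(z)$ of value $n(z)$ with at most $K$ adders.

### 4.2 Costs and types

Fix $z$ and write $\Gamma=\Gamma(z)$. The *cost* of a full path $\pi$ is $\Lambda-\omega(\pi)$. The *depth* $\delta(g)$ of an edge, or $\delta(v)$ of a vertex, is the least cost of a full path through it.

There are at most $2^K$ full paths, so the last edge has depth at most $K$. Every full path has weight between $-2^K$ and $\Lambda$. For the lower bound, repeatedly merge equal summands of $\sum_\pi2^{\omega(\pi)}$. There are fewer than $2^K$ merges, and no negative exponent remains at the end.

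Let $\operatorname{pre}(v)$ be the largest weight of a path from the source to $v$, and $\operatorname{suf}(v)$ the largest weight of a path from $v$ to the sink. For an edge $g=(u,v)$ put
$$\varphi(g)=\operatorname{pre}(v)-\operatorname{pre}(u)-\omega(g),\qquad\psi(g)=\operatorname{suf}(u)-\operatorname{suf}(v)-\omega(g).$$
Both numbers are nonnegative. Every vertex except the source has an incoming edge with $\varphi=0$, and every vertex except the sink has an outgoing edge with $\psi=0$. For a full path $\pi$ through $g$, telescoping gives
$$\operatorname{cost}(\pi)=\delta(g)+\sum_{g'\text{ before }g}\varphi(g')+\sum_{g'\text{ after }g}\psi(g'). \tag{1}$$

For $\kappa\in[P]$ define the set of *entry edges*
$$\mathcal F_\kappa=\{g=(u,v):\ \delta(v)\le y_\kappa<\delta(g)\le y_\kappa+2W\}.$$
Let $\mathcal F_0$ consist of the last edge, and put $y_0=0$. These sets are pairwise disjoint.

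We collect these data in an acyclic graph $\mathcal N$ with costs on its arcs. It has *roots* $r_0,\dots,r_P$, two copies $v^-,v^+$ of each vertex of $\Gamma$, and a node $[g]$ for each $g\in\mathcal F_0\cup\dots\cup\mathcal F_P$. The arcs are as follows.

- Each edge $g=(u,v)$ gives an arc $v^-\to u^-$ of cost $\varphi(g)$ and an arc $u^+\to v^+$ of cost $\psi(g)$.
- Each $g=(u,v)\in\mathcal F_\kappa$ also gives an arc $r_\kappa\to[g]$ of cost $\delta(g)-y_\kappa$, and arcs $[g]\to u^-$ and $[g]\to v^+$ of cost $0$.

All costs are nonnegative integers. There are at most $5(2K+1)\le15K$ arcs, and a directed path has at most $K+3$ arcs. Let $d_\kappa(e)$ be the least cost of a directed path that starts at $r_\kappa$ and ends with the arc $e$, or $\infty$ if there is none.

A *term* of $\kappa$ is a pair $(g,\pi)$, where $g\in\mathcal F_\kappa$ and $\pi$ is a full path through $g$. We regard it as a set of arcs. It contains the three arcs at $[g]$, the negative copies of the edges before $g$, and the positive copies of the edges after $g$. By (1), its total cost is $\operatorname{cost}(\pi)-y_\kappa$.

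Each $\kappa$ has at most $(2K+1)2^K\le2^{3K}$ terms. Any path from $r_\kappa$ can be completed to a term using arcs of cost zero. Therefore
$$d_\kappa(e)\text{ is the least cost of a term of }\kappa\text{ containing }e. \tag{2}$$
Let $\operatorname{val}_\kappa$ be the sum of $2^{-\text{cost}}$ over the terms of $\kappa$. A window $\kappa\in[P]$ is *clean* if
$$|\operatorname{val}_\kappa-w_{\bar\kappa}|\le2^{-W}.$$

The root $r_0$ describes $\Gamma$ itself, and $\operatorname{val}_0=n(z)/2^\Lambda$. Assign to the last edge the arc leaving $r_0$, and to every other edge its negative copy. Then the arc assigned to $g$ has $d_0=\delta(g)$. The cost of a full path is the total cost of the arcs assigned to its edges.

Next, consider all nonzero integers of the form
$$d_\kappa(e)-d_\kappa(e')+h,\qquad 0\le\kappa\le P,\quad0\le h\le T, \tag{3}$$
where both values $d_\kappa$ are finite. There are $K^{O(1)}$ of them. By (2), each has absolute value $O(\Lambda+2^K)$, and hence $O(K^2)$ prime divisors. So the least prime $p$ dividing none of them satisfies $p=K^{O(1)}$.

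The *type* of $z$ consists of:

- the unweighted graph $\Gamma$, with its vertices and edges numbered;
- the sets $\mathcal F_\kappa$ and the set of clean windows;
- the prime $p$ and the costs of all arcs of $\mathcal N$ modulo $p$.

There are at most $K^{c_2K}$ types, where $c_2$ is an absolute constant that does not depend on $c_1$. Hence some set $\Omega$ of vectors of one type satisfies
$$|\Omega|\ge\tfrac13K^{-c_2K}|\mathcal Z|. \tag{4}$$
All members of $\Omega$ have the same graph $\mathcal N$ and the same terms. Only the costs vary.

### 4.3 Rigidity

Within $\Omega$, an approximation of $\operatorname{val}_\kappa$ determines the part of $\mathcal N$ near $r_\kappa$. The proof depends on all terms contributing positively.

**Lemma 4.2 (Rigidity Lemma).** *Let $z,z'\in\Omega$ and $0\le\kappa\le P$. Suppose that $|\operatorname{val}_\kappa(z)-\operatorname{val}_\kappa(z')|\le2^{-L-1}$. If an arc has $d_\kappa\le L$ in one of $z,z'$, then it has the same cost and the same value of $d_\kappa$ in both.*

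*Proof.* We use primes for quantities belonging to $z'$. Call an arc *changed* if its two costs differ. Let $L_0$ be the minimum of $d_\kappa(e)$ and $d'_\kappa(e)$ over all changed arcs $e$. It suffices to show that $L_0>L$, because then a path of cost at most $L$ in either vector contains no changed arc.

Suppose that $L_0\le L$. By symmetry, assume that $L_0=d'_\kappa(e)$ for a changed arc $e$. Take a cheapest path in $z'$ from $r_\kappa$ ending with $e$. After truncating it, we may assume that $e$ is its only changed arc.

The part of this path before $e$ is also a cheapest path to the tail of $e$ in $z$. Indeed, a competitor without changed arcs has equal costs in $z$ and $z'$, while a competitor with a changed arc costs at least $L_0$. Consequently,
$$d_\kappa(e)-L_0=\operatorname{cost}(e)-\operatorname{cost}'(e),$$
which is a nonzero multiple of $p$.

Terms without changed arcs contribute equally to the two values. By (2), the other terms contribute at least $2^{-L_0}$ in $z'$, so they contribute at least $2^{-L_0-1}$ in $z$. One of them therefore has cost at most $L_0+3K+1$ in $z$. It contains a changed arc $e^*$ with $L_0\le d_\kappa(e^*)\le L_0+T$.

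Put $h=d_\kappa(e^*)-L_0$. Then $d_\kappa(e)-d_\kappa(e^*)+h$ is a nonzero multiple of $p$ of the form (3). This contradicts the choice of $p$. ∎

### 4.4 Unpredictable coordinates

Order the coordinates as $x_1,\dots,x_P,y_1,\dots,y_P$. Given $z\in\Omega$ and one coordinate, consider the members of $\Omega$ that agree with $z$ on all earlier coordinates. The *reference* $z^\circ$ is the one with the largest value of the given coordinate, with ties broken lexicographically. It depends only on the earlier coordinates of $z$. We mark its quantities by $\circ$.

The coordinate is *predictable* in $z$ if its value is close to its value in $z^\circ$, or to one of the finite numbers $d^\circ_\kappa(e)$. Here "close" means at distance at most $T^2$ for an $x$-coordinate, and at most $4W$ for a $y$-coordinate.

**Lemma 4.3.** *If $c_1$ is large enough, then some $z\in\Omega$ has fewer than $P/4$ predictable coordinates.*

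*Proof.* Given the earlier coordinates, there are at most $1+15K(P+1)$ numbers to which a coordinate can be close. Since $R=QW$, the predictable values form at most a fraction $K^{O(1)}/Q\le Q^{-1/2}$ of its range.

Fix a set of $\lceil P/4\rceil$ coordinates. Choosing the coordinates in order, we see that at most $Q^{-P/8}|\mathcal Z|$ members of $\Omega$ are predictable on this entire set. Summing over all sets gives at most
$$2^{2P}Q^{-P/8}|\mathcal Z|\le2^{4K}K^{-c_1K/8}|\mathcal Z|$$
vectors. For large $c_1$, this is smaller than the bound in (4). ∎

This is the step that relies on the gap. We only ask to control three quarters of the coordinates, and so a polynomial $Q$ suffices when $C$ is constant.

Fix a vector $z$ given by Lemma 4.3. The next two lemmas describe its unpredictable coordinates.

**Lemma 4.4.** *If $y_\kappa$ is not predictable, then the window $\kappa$ is clean.*

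*Proof.* Write $y=y_\kappa$ and $w=w_{\bar\kappa}$, and let $z^\circ$ be the reference for this coordinate. Then $y_\kappa^\circ>y+4W$, and no edge has depth within $4W$ of $y$ in $z^\circ$.

The number $U=1+\sum_{1\le\kappa'<\kappa}w_{\bar\kappa'}2^{-y_{\kappa'}}$ is the same in both vectors, and
$$0\le\operatorname{val}_0-U-w2^{-y}\le2^{-y-4W},\qquad0\le\operatorname{val}_0^\circ-U\le2^{-y-4W}. \tag{5}$$
Since $w\le1/8$, Lemma 4.2 applies to $r_0$ with $L=y$. Thus the edges of depth at most $y$ are the same in $z$ and $z^\circ$. Call them *old*. They have equal depths in both vectors, so these depths are less than $y-4W$. Every other edge has depth greater than $y+4W$ in $z^\circ$.

Call a full path *old* if all its edges are old. Such a path has the same cost in both vectors. In $z^\circ$, the remaining paths contribute at most $2^{K-y-4W}$ to $\operatorname{val}_0^\circ$. By (5), the total contribution of the old paths is therefore within $2^{K-y-4W}$ of $U$. Applying (5) again, in $z$ we obtain
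$$\Big|\sum_{\pi\text{ not old}}2^{y-\operatorname{cost}(\pi)}-w\Big|\le2^{K+1-4W}. \tag{6}$$

We now compare this sum with $\operatorname{val}_\kappa$, which counts each path once for every edge of $\mathcal F_\kappa$ on it. Old paths contain no such edge. We claim that a path $\pi$ that is not old and has cost at most $y+2W$ contains exactly one.

The last edge of $\Gamma$ is old. So the last non-old edge of $\pi$ is followed by an old edge, and hence belongs to $\mathcal F_\kappa$.

Suppose that $\pi$ contains two edges $g_1,g_2\in\mathcal F_\kappa$, in this order, and let $v$ be the head of $g_1$. Then $\delta(v)\le y$, which implies $\delta(v)<y-4W$. Exchange the parts after $v$ of $\pi$ and of a cheapest full path through $v$. This produces one full path through $g_1$ and one through $g_2$, so
$$\operatorname{cost}(\pi)+\delta(v)\ge\delta(g_1)+\delta(g_2)>2y.$$
Thus $\operatorname{cost}(\pi)>y+4W$, a contradiction. This proves the claim.

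Paths of cost greater than $y+2W$ account for a discrepancy of at most $2^{3K-2W}$. Together with (6), this gives
$$|\operatorname{val}_\kappa-w|\le2^{3K-2W}+2^{K+1-4W}\le2^{-W}. \qquad ∎$$

By Lemmas 4.3 and 4.4, all but at most $m/4$ rows have a clean window. Choose one for each such row, and let $\mathcal R$ be the set of chosen windows. For an arc $e$ put
$$d(e)=\min_{\kappa\in\mathcal R}d_\kappa(e).$$

**Lemma 4.5.** *Suppose that $x=x_\mu$ is not predictable, and let $\kappa\in\mathcal R$.*

1. *If $A_{\bar\kappa\bar\mu}=0$, then no arc $e$ satisfies $|d_\kappa(e)-x|\le T^2$.*
2. *If $A_{\bar\kappa\bar\mu}>0$, then some arc $e$ satisfies $x-T\le d(e)\le d_\kappa(e)\le x+T$.*

*Proof.* Let $z^\circ$ be the reference for $x_\mu$, so $x_\mu^\circ>x+T^2$. Cleanness is part of the type, so the windows of $\mathcal R$ are also clean in $z^\circ$.

The two vectors agree on $x_1,\dots,x_{\mu-1}$. In either vector, the later coordinates contribute between $0$ and $2^{B-x-Q}$ to each $w_i$. Hence every $\nu\in\mathcal R$ satisfies
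$$\Big|\operatorname{val}_\nu-\operatorname{val}^\circ_\nu-A_{\bar\nu\bar\mu}\big(2^{-x}-2^{-x_\mu^\circ}\big)\Big|\le2^{B+1-x-Q}. \tag{7}$$

If $A_{\bar\kappa\bar\mu}=0$, then (7) allows us to apply Lemma 4.2 to $\kappa$ with $L=x+T^2$. An arc with $|d_\kappa(e)-x|\le T^2$ would have $d_\kappa^\circ(e)=d_\kappa(e)$, making $x_\mu$ predictable. This proves the first statement.

For the second, (7) gives $|\operatorname{val}_\nu-\operatorname{val}_\nu^\circ|\le2^{B+1-x}$ for every $\nu\in\mathcal R$. Lemma 4.2 with $L=x-T$ shows that every arc with $d(e)\le x-T$ has the same cost in $z$ and $z^\circ$.

Suppose that the required arc does not exist. Then every arc with $d_\kappa(e)\le x+T$ has $d(e)<x-T$, and so has the same cost in both vectors. By (2), every term of $\kappa$ with cost at most $x+T$ in $z$ has the same cost in $z^\circ$. Therefore
$$\operatorname{val}_\kappa-\operatorname{val}_\kappa^\circ\le2^{3K-x-T}<2^{-x-1}.$$
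However, $A_{\bar\kappa\bar\mu}\ge1$ and (7) imply that this difference is at least $2^{-x-1}$, a contradiction. ∎

### 4.5 Extracting a network

*Proof of Theorem 1.4.* The first assertion is Lemma 4.1. For the second, it remains to deduce $\operatorname{net}(A)\le30K$ from the assumption made after that lemma.

Keep the rows that have a window in $\mathcal R$. Keep the columns $j$ that have an unpredictable coordinate $x_\mu$ with $\bar\mu=j$, and choose one such coordinate $x(j)$ for each of them. At most $m/4$ rows and at most $m/4$ columns are lost.

Restrict $\mathcal N$ to the part reachable from the roots $r_\kappa$ with $\kappa\in\mathcal R$. Let $d(v)$ be the distance from this set of roots to the node $v$. For an arc $e=(u,v)$ we have $d(e)=d(u)+\operatorname{cost}(e)$. Define its *excess* as $d(e)-d(v)\ge0$. The excesses along a path from a root to $u$ sum to the cost of that path minus $d(u)$.

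Build a network as follows.

- The source for row $\bar\kappa$ is $r_\kappa$, for $\kappa\in\mathcal R$.
- Retain the arcs of excess at most $2T$.
- For each kept column $j$, add a new sink. For every arc $e$ with $|d(e)-x(j)|\le T$, whether retained or not, join the tail of $e$ to this sink.

The numbers $x(j)$ are more than $2T$ apart. So each arc of $\mathcal N$ creates at most one new arc, and the network has at most $30K$ arcs.

Suppose that $A_{\bar\kappa j}>0$, and take the arc $e$ from Lemma 4.5(2). Its tail is joined to the sink of $j$. A cheapest path from $r_\kappa$ to this tail has total excess $d_\kappa(e)-d(e)\le2T$, so all its arcs are retained. Thus row $\bar\kappa$ reaches column $j$.

Conversely, suppose that row $\bar\kappa$ reaches column $j$. Then a path of retained arcs leads from $r_\kappa$ to the tail of an arc $e$ with $|d(e)-x(j)|\le T$. This path has at most $K+3$ arcs, so
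$$x(j)-T\le d_\kappa(e)\le d(e)+2T(K+3)\le x(j)+T^2 .$$
Lemma 4.5(1) gives $A_{\bar\kappa j}>0$.

The network therefore represents the kept submatrix, and $\operatorname{net}(A)\le30K=30CB$. ∎

## 5 Lower bounds for addition chains and shift-and-add multiplication

We now combine the two reductions.

**Lemma 5.1.** *Given a graph $G$ on sufficiently many vertices $k$ and a positive integer $C\le k^{1/3}$, one can compute an integer $B\ge k$ and sample an integer $n$ in time $k^{O(C)}$, such that:*

1. *if $\chi(G)\le k^{1/4}$, then $s(n)$ and $\operatorname{add}(n)$ are both at most $5B$;*
2. *if $\alpha(G)\le k^{1/4}$, then with probability at least $2/3$ both exceed $CB/5$.*

*Proof.* Apply Theorem 3.1 and then Theorem 1.4. In the second case, $\operatorname{net}(A)=\Omega(k^{1/2}B)>30CB$ for large $k$. So $\operatorname{add}(n)>CB$ with probability at least $2/3$, and Lemma 2.1 gives the bound on $s(n)$. ∎

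The bit length of $n$ satisfies $\log N=O(C\log k)$, and $N$ tends to infinity with $k$. An approximation algorithm with ratio below $C/25$ distinguishes the two cases of Theorem 2.2 with bounded error. It remains to choose $C$.

*Proof of Theorem 1.1.* Take a constant $C>25\gamma$. The reduction then runs in polynomial time, so the approximation algorithm gives $\mathrm{NP}\subseteq\mathrm{BPP}$. ∎

*Proof of Theorem 1.2.* For the first statement, assume that $\varepsilon<1$ and take $C=\lceil(\log k)^{1/\varepsilon}\rceil$. Then
$$(\log N)^{1-\varepsilon}=O\big((\log k)^{1/\varepsilon-\varepsilon}\big)=o(C),$$
and the total running time is quasi-polynomial in $k$.

For the second statement, fix $0<\beta\le1/3$ and take $C=\lfloor k^\beta\rfloor$. Then $\log N/\log\log N=O(C/\beta)$, so $\gamma(N)=o(C)$. The running time is $2^{O(k^\beta\log k)}$. Since $k$ is polynomial in $t$ and $\beta$ is arbitrary, the claim follows. ∎

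*Proof of Corollary 1.3.* Take $C=50$. The two cases of Lemma 5.1 become $\ell(n)\le\lfloor\log n\rfloor+5B$ and $\ell(n)>\lfloor\log n\rfloor+10B$. Here $N=k^{O(1)}$ and $B\ge k$, so $N^\varepsilon\le B$ for a suitable constant $\varepsilon>0$. An estimate with this additive error separates the two cases. ∎

## 6 Conclusions

We have shown that the part of an addition chain beyond the compulsory $\lfloor\log n\rfloor$ steps cannot be optimized within any constant factor, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. Three questions remain open.

First, we have no matching algorithm. Our lower bound stops at roughly $\log N/\log\log N$, because each random exponent carries only $O(\log N)$ bits. Is the true threshold polylogarithmic or polynomial in $N$?

Second, the reduction is randomized, and its soundness is a counting argument. Making it deterministic appears to require explicit integers with very many small steps.

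Finally, the proof does not cover subtraction. The Rigidity Lemma uses positivity, and the matrices of Section 3 are easy to evaluate with subtractions whatever the graph $G$ is. Excluding constant-factor approximations for addition–subtraction chains would require different hard instances.

## References

[1] I. Bliznets, M. Cygan, P. Komosa, L. Mach, M. Pilipczuk. Lower bounds for the parameterized complexity of Minimum Fill-In and other completion problems. *SODA*, 2016.

[2] J. Boyar, P. Matthews, R. Peralta. Logic minimization techniques with applications to cryptology. *J. Cryptology* 26, 2013.

[3] A. Brauer. On addition chains. *Bull. Amer. Math. Soc.* 45, 1939.

[4] M. Charikar, E. Lehman, D. Liu, R. Panigrahy, M. Prabhakaran, A. Sahai, A. Shelat. The smallest grammar problem. *IEEE Trans. Inform. Theory* 51, 2005.

[5] P. Downey, B. Leong, R. Sethi. Computing sequences with addition chains. *SIAM J. Comput.* 10, 1981.

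[6] P. Erdős. Remarks on number theory III: On addition chains. *Acta Arith.* 6, 1960.

[7] U. Feige, J. Kilian. Zero knowledge and the chromatic number. *J. Comput. Syst. Sci.* 57, 1998.

[8] N. Fiege, T. Cantaloube, M. Lange, C. Solnon. Reopening Pandora's box: Complexity results of shift-addition/subtraction sequences. arXiv:2612.02080, 2026.

[9] S. B. Gashkov, I. S. Sergeev. On the complexity of linear Boolean operators with thin matrices. *J. Appl. Ind. Math.* 5, 2011.

[10] S. Hirahara. NP-hardness of learning programs and partial MCSP. *FOCS*, 2022.

[11] S. Jukna, I. Sergeev. Complexity of linear Boolean operators. *Found. Trends Theor. Comput. Sci.* 9, 2013.

[12] D. E. Knuth. *The Art of Computer Programming, Vol. 2: Seminumerical Algorithms*. Third edition, Addison-Wesley, 1997.

[13] E. I. Nechiporuk. On a Boolean matrix. *Problemy Kibernetiki* 21, 1969.

[14] J. Orlin. Contentment in graph theory: Covering graphs with cliques. *Indag. Math.* 39, 1977.

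[15] N. Pippenger. On the evaluation of powers and monomials. *SIAM J. Comput.* 9, 1980.

[16] L. G. Valiant. Negation can be exponentially powerful. *Theor. Comput. Sci.* 12, 1980.

[17] D. Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. *Theory of Computing* 3, 2007.

## Appendix A: Problem definitions

**Small Steps**
*Input:* A positive integer $n$ in binary.
*Task:* Minimize $r-\lfloor\log n\rfloor$ over addition chains $a_0,\dots,a_r$ for $n$.

**Shift-and-Add Multiplication**
*Input:* A positive integer $n$ in binary.
*Task:* Minimize the number of adders in an adder graph of value $n$.

**Gap Colouring**
*Input:* A graph $G$ on $k$ vertices.
*Case 1:* $\chi(G)\le k^{1/4}$.
*Case 2:* $\alpha(G)\le k^{1/4}$.
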